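\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\sC}{\mathscr C}
\newcommand{\sS}{\mathscr S}
\newcommand{\sY}{\mathscr Y}
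\newcommand{\Ret}{\mathrm{Ret}}
\newcommand{\dist}{\mathrm{dist}}
\renewcommand{\epsilon}{\varepsilon}

\title[Cobham rigidity for self-affine patterns]{Cobham rigidity for self-affine patterns:\\ two independent hierarchies force a model set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider repetitive Euclidean patterns of finite local complexity that are substitutional for two multiplicatively independent linear expansions. The expansions need not commute or be diagonalisable, and no lattice, Pisot or Meyer condition is assumed. Cobham's theorem suggests that such a pattern should be periodic, but this fails already in the plane. We prove the rigidity statement that replaces it: the pattern is mutually locally derivable with a regular model set whose windows are bounded by finitely many affine subspaces of the internal space. In particular, it has pure point spectrum and both expansions are of Pisot type. The pattern is fully periodic unless the pair of expansions has a quotient of one of two explicit arithmetic types, both of which do support non-periodic examples. In the plane, the only such patterns that are not fully periodic are Toeplitz colourings with finitely many singular points and cut and project sets from totally real cubic fields.
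\end{abstract}

\maketitle

\section{Introduction}

The tiles of a Penrose tiling can be regrouped, by a local rule, into a Penrose tiling that is larger by the golden mean. No local rule regroups them into one that is larger by a factor of two. Recognisability theorems \cite{Mos92,Sol98} say that a hierarchical pattern remembers its hierarchy once the substitution has been specified, and Walton \cite{Wal25} has proved this, modulo periods, for very general patterns of finite local complexity (FLC). This paper concerns the other half of the uniqueness problem: to what extent does a pattern remember its inflation?

For sequences, the answer is Cobham's theorem \cite{Cob69}: a sequence that is automatic in two multiplicatively independent bases is eventually periodic. It was extended to \(\N^k\) by Semenov \cite{Sem77} and to symbolic substitutions by Durand \cite{Dur11}. For tilings, Holton, Radin and Sadun \cite{HRS05} related the stretching factors of conjugate self-similar systems, and Cortez and Durand \cite{CD08} showed that two self-\emph{similar} tiling systems with a common non-periodic tiling factor have multiplicatively dependent stretching factors. In these results, supertiles of the two hierarchies have comparable shapes. Recent work treats colourings of a lattice: the Gaussian integers \cite{BFY25}, orders in number fields \cite{CS26} and certain pairs of integer matrices \cite{Bur26}. We know of no earlier result for general self-\emph{affine} tilings, whose return vectors are typically dense and whose supertiles can have unrelated eccentricities in the two hierarchies.

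In this generality the expected conclusion is false. Chiera and Safer \cite{CS26} point out a non-periodic colouring of \(\Z[\sqrt2]\) that is automatic in bases \(3\) and \(3(1+\sqrt2)\). There are also counterexamples with no underlying lattice: a planar cut and project set built from a totally real cubic field can be inflated by two independent units (Example \ref{ex:unit}). Both kinds of example are algebraic, with very simple windows. Our main result is that this is always so.

We use the framework of \cite{Wal25,HKW25}. Let \(E\) be a Euclidean space and \(L\) an expansion of \(E\), that is, a linear map whose eigenvalues all have modulus greater than \(1\). A pattern \(\cP\) is \(L\)-sub if it is locally derivable from \(L\cP'\) for some \(\cP'\) in its hull. This covers self-affine and pseudo self-affine tilings. Up to mutual local derivability (MLD), an FLC tiling is a coloured Delone set, so we work with the latter.

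\begin{definition}\label{def:independent}
Expansions \(L\) and \(M\) are \textbf{independent} if one of the following holds:
\begin{itemize}
\item[(i)] \(\lambda^a \neq \mu^b\) for all eigenvalues \(\lambda\) of \(L\) and \(\mu\) of \(M\), and all \(a,b \geq 1\);
\item[(ii)] \(L\) and \(M\) commute, and \(L^a - M^b\) is invertible for all \(a,b \geq 1\).
\end{itemize}
\end{definition}

\begin{mainthm}\label{thm:A}
Let \(\cP\) be a repetitive FLC coloured Delone set that is both \(L\)-sub and \(M\)-sub, for independent expansions \(L\) and \(M\). Then \(\cP\) is MLD to a regular model set whose windows have boundaries in finitely many proper affine subspaces of the (adelic) internal space. In particular, \(\cP\) is a Meyer set with pure point dynamical spectrum. The eigenvalues of \(L\) form a Pisot family, as do those of \(M\).
\end{mainthm}

The precise version is Theorem \ref{thm:rigidity}. Here, a Pisot family is a set of algebraic integers containing each of their conjugates of modulus at least \(1\). Read contrapositively, Theorem \ref{thm:A} says that a self-affine tiling with any continuous spectrum cannot have two independent inflations. It is an analogue for tilings of the higher rank rigidity of Furstenberg and Berend \cite{Fur67,Ber83}, except that the algebraic model is part of the conclusion.

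We also determine which faces a window can have, and so identify all obstructions to Cobham's conclusion.

\begin{definition}\label{def:exceptional}
A pair of expansions \((L,M)\) of \(E\) is
\begin{itemize}
\item of \textbf{lattice type} if \(E\) has a lattice \(\Gamma\) with \(L^n\Gamma = M^n\Gamma \subseteq \Gamma\) for all \(n \geq 0\);
\item of \textbf{unit type} if, for a number field \(K\) with a real place \(v\), we can identify \(E\) with \((K \otimes \R)/K_v\) so that \(L\) and \(M\) are multiplications by units of \(K\).
\end{itemize}
It is \textbf{exceptional} if some positive powers of \(L\) and \(M\) preserve a subspace \(E' \neq E\) and induce a pair of one of these types on \(E/E'\).
\end{definition}

\begin{mainthm}\label{thm:B}
In Theorem \ref{thm:A}, if \((L,M)\) is not exceptional then \(\cP\) has a full rank lattice of periods. Conversely, for every pair of lattice or unit type there is a non-periodic, repetitive FLC coloured Delone set that is both \(L^2\)-sub and \(M^2\)-sub.
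\end{mainthm}

\begin{maincor}\label{cor:C}
In Theorem \ref{thm:A}, suppose that \(\dim E = 2\), or that no non-zero proper subspace of \(E\) is preserved by positive powers of both \(L\) and \(M\). Then, after replacing \(L\) by a power, \(\cP\) is MLD to a translate of one of the following:
\begin{enumerate}
\item a fully periodic pattern;
\item a colouring of a lattice \(\Gamma\) that extends continuously to all but finitely many points of \(\varprojlim \Gamma/L^n\Gamma\);
\item a cut and project set given by a lattice in a number field \(K\) of degree \(\dim E+1\), with internal space a real completion of \(K\) and windows finite unions of intervals.
\end{enumerate}
If \(\dim E = 2\), the field in (3) is a totally real cubic.
\end{maincor}

Two restrictions should be noted. We assume repetitivity, and we assume that the pattern itself carries both hierarchies, so common topological factors as in \cite{CD08} are not treated. Nevertheless, the proof depends on Walton's results for pattern spaces that are not minimal, which we apply to a space of pairs of patterns.

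Several other ideas come from earlier work. Lifting a tiling to the span of its return vectors is due to Thurston, see \cite{KS10,Kwa16}. Proposition \ref{prop:thick} adapts the Fourier method of Cassels and Schmidt \cite{Cas59,Sch60} (see also \cite{Hos00}), with a digit argument in the manner of Senge and Straus \cite{SS73}. Unit equations are used against sparse automatic sets in \cite{CS26}. The last step of the proof uses the coincidence rank \cite{BK13} and a density argument modelled on \cite{Sol97}.

\subsection{Organisation of paper}
Section \ref{sec:patterns} recalls substitutional pattern spaces, introduces the rational space \(V\) of return vectors and proves a Diophantine lemma, through which independence is used. In Section \ref{sec:meyer} we show that the expansions are hyperbolic on \(V\) and deduce the Meyer property. Section \ref{sec:thin} shows that thin, locally defined subsets of doubly substitutional patterns lie along finitely many subspaces. In Section \ref{sec:rigidity} we state the rigidity theorem, derive its consequences and then prove it. Examples, including the converse in Theorem \ref{thm:B}, are in Section \ref{sec:examples}.

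\section{Patterns and return vectors}\label{sec:patterns}

\subsection{Substitutional pattern spaces}
Write \(|\cdot|\) for the norm of \(E\) and \(B_R\) for the closed ball of radius \(R\) at the origin. In this paper a \textbf{pattern} is a uniformly discrete FLC subset of \(E\), coloured with finitely many colours. We write \(\gamma \in \cP\) when \(\gamma\) is one of its points. The patch \(\cP[x,X]\) is the restriction of \(\cP - x\) to \(X\), and \(\cP[x,R] = \cP[x,B_R]\). Patterns with the same patches are locally isomorphic (LI). A \textbf{pattern space} is a translation invariant set of patterns that is compact in the local topology. It is \textbf{\(L\)-sub} when it has a surjective substitution \(\sigma = S \circ L\), with \(S \colon L\Omega \to \Omega\) a local derivation map. See \cite{Wal25,BG13} for details.

\begin{theorem}[Walton]\label{thm:walton}
Let \(L\) be an expansion.
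\begin{enumerate}
\item The hull of an \(L\)-sub pattern is \(L\)-sub, and substitutions can be transported along MLD equivalences \cite[Theorem 4.23, Proposition 4.3]{Wal25}.
\item An \(L\)-sub pattern space has finitely many LI-classes, and a power of \(\sigma\) fixes each of them \cite[Theorem 4.13, Corollary 4.16]{Wal25}.
\item Let \(\sigma\cP = \cP\). For each \(R\) there is \(R'\) such that, if \(\cP[x,R'] = \cP[0,R']\), then \(\cP[L^{-1}(x+g),R] = \cP[0,R]\) for some period \(g\) of \(\cP\) \cite[Proposition 5.8]{Wal25}.
\end{enumerate}
\end{theorem}

We replace expansions and their substitutions by positive powers whenever convenient. So we may assume that \(\sigma\) fixes LI-classes and that \(|Lx| \geq 2|x|\). If \(c \geq 1\) is a derivation radius of \(S\), then by induction
\begin{equation}\label{eq:agree}
\cP[x,R+c] = \cQ[y,R+c] \ \Longrightarrow \ (\sigma^n\cP)[L^nx, L^nB_R + B_c] = (\sigma^n\cQ)[L^ny, L^nB_R+B_c].
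\end{equation}
Every \(\gamma \in \sigma\cP\) can be written as \(L\gamma' + d\) with \(\gamma' \in \cP\) and \(|d| \leq c\). We call any such \(\gamma'\) a \textbf{parent} of \(\gamma\), and speak accordingly of ancestors and descendants. An \(n\)th ancestor \(\gamma_n\) of \(\gamma\) satisfies \(|L^{-n}\gamma - \gamma_n| \leq c\).

\begin{lemma}\label{lem:fixed}
Each LI-class of an \(L\)-sub pattern space contains a fixed point of a power of \(\sigma\).
\end{lemma}

\begin{proof}
Let \(\cP_0\) be non-empty. Choose \(\cP_n\) with \(\sigma\cP_{n+1} = \cP_n\), and points \(\gamma_n \in \cP_n\), each a parent of the one before. Some patch \(q\) equals \(\cP_n[\gamma_n,4c]\) for infinitely many \(n\). Take two such indices \(i<j\), and put \(p = j-i\) and \(a = (1-L^p)^{-1}(\gamma_i - L^p\gamma_j)\), so that \(|a| \leq 2c\). Both \(\cQ = \cP_j - \gamma_j + a\) and \(\sigma^p\cQ\) show \(q\) at \(a\). By \eqref{eq:agree}, every \(\sigma^{pk}\cQ\) shows \(q\) at \(a\) and agrees with \(\sigma^{p(k+1)}\cQ\) on \(L^{pk}B_c\). The limit \(\cQ_\infty\) is fixed by \(\sigma^p\) and lies in the hull of \(\cP_0\). For infinitely many \(n\), the pattern \(\sigma^n\cQ_\infty\), which is LI to \(\cQ_\infty\), contains \(\cP_0[\gamma_0,L^nB_{2c}]\). So \(\cQ_\infty\) is LI to \(\cP_0\).
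\end{proof}

Let \(\cA = \sigma\cA\) be non-empty and \(R \geq 4c\). The \textbf{type} of \(\gamma \in \cA\) is \(\cA[\gamma,R]\). By \eqref{eq:agree}, it determines the vectors \(d \in B_c\) with \(L\gamma+d \in \cA\), and the types of these points. This gives a finite graph on the types, with edges labelled by affine maps \(v \mapsto Lv+d\). Any locally derivable subset of \(\cA\) is a union of type classes, once \(R\) is large. Define
\[
\Ret = \{r \in E \mid \cA[r,R] = \cA[0,R]\}, \qquad C_k(L,F) = \Big\{ \sum_{i<k} L^i d_i \ \Big| \ d_i \in F \Big\}.
\]

\begin{lemma}\label{lem:pump}
\begin{enumerate}
\item We have \(L\,\Ret \subseteq \Ret\), and the rational span of \(\Ret\) does not depend on \(R\). For each finite \(F \subseteq \Ret\) there is \(p\) with \(C_k(L^p,F) \subseteq \Ret\) for all \(k\).
\item There are \(p \geq 1\) and a finite set \(F_0\) such that each \(\gamma \in \cA\) has some \(a \in F_0\) for which all \(a + L^{pn}(\gamma-a)\), \(n \geq 0\), are points of \(\cA\) with the type of \(\gamma\).
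\end{enumerate}
\end{lemma}

\begin{proof}
If \(r \in \Ret\), then \(\cA\) agrees at \(0\) and \(L^nr\) on \(L^nB_{R-c}+B_c\). This gives the first two claims, and also \(L^p\Ret + F \subseteq \Ret\) for large \(p\). For (2), two ancestors \(\gamma_i\), \(\gamma_j\) of \(\gamma = \gamma_0\) have the same type, with \(i<j\) bounded. Let \(g\) and \(h\) be the affine maps read along the paths from \(\gamma_j\) to \(\gamma_i\) and from \(\gamma_i\) to \(\gamma\). Each \(hg^n(\gamma_i)\) has the type of \(\gamma\). Take \(a\) to be the image under \(h\) of the fixed point of \(g\), and \(p\) a multiple of all possible \(j-i\).
\end{proof}

\subsection{The return space}\label{sec:return}
From now until Section \ref{sec:examples}, \(\cP\), \(L\) and \(M\) are as in Theorem \ref{thm:A}. The hull \(\Omega\) of \(\cP\) is minimal and has substitutions \(\sigma_L\) and \(\sigma_M\). These have fixed points \(\cP_L\) and \(\cP_M\), with return sets \(\Ret_L\) and \(\Ret_M\). By FLC, the return sets generate finitely generated groups \(\Gamma_L\) and \(\Gamma_M\).

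Each patch of \(\cP_L\) recurs along a translate of some \(L^n\Ret_L\). So, among the rational spans of the sets of return vectors of patches, \(\Q\Gamma_L\) is the smallest. This description does not mention \(L\), hence
\[
V = \Q\Gamma_L = \Q\Gamma_M \subseteq E
\]
is a finite-dimensional rational vector space on which both \(L\) and \(M\) act. A \textbf{lattice of \(V\)} is a finitely generated subgroup spanning it. A subspace of \(V\) is \textbf{invariant} if both \(L\) and \(M\) preserve it. We fix a norm \(\|\cdot\|\) on \(V_\R = V \otimes \R\).

Replace \(\cP_L\) by the MLD pattern \(\Ret_L\), coloured by large patches of \(\cP_L\), and change \(\Omega\) accordingly. Conjugating \(\sigma_M\) by a translation, assume that \(0 \in \cP_M\). We take return sets in these new patterns. Now \(\cP_L\) and \(\cP_M\) are supported in \(V\), and both substitutions preserve the property of being supported in \(V\).

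Since \(L\Gamma_L \subseteq \Gamma_L\) and \(V\) spans \(E\), the eigenvalues of \(L\) on \(V\) are algebraic integers, and they are the conjugates of its eigenvalues on \(E\). So \(L\) has an expanding eigenvalue on each non-zero \(L\)-invariant subquotient of \(V\), and likewise for \(M\). After passing to powers we have:
\begin{itemize}
\item[(N)] for each of \(L\) and \(M\), no eigenvalue and no quotient of distinct eigenvalues is a root of unity;
\item[(I)] if eigenvalues \(\lambda\) of \(L\) and \(\mu\) of \(M\) satisfy \(\lambda^a = \mu^b\) with \(a,b \geq 1\), then their spectral projections on \(V \otimes \C\) satisfy \(\Pi^L_\lambda \Pi^M_\mu = \Pi^M_\mu \Pi^L_\lambda = 0\).
\end{itemize}
In case (ii) of Definition \ref{def:independent}, (I) holds because otherwise \(L^a - M^b\) would be singular on \(V\). In case (i) there are no such \(\lambda\) and \(\mu\). To see this, apply a Galois automorphism making \(\lambda\), and hence \(\mu\), of maximal modulus among its conjugates. By \cite{Sol07}, \(\cP_L\) is MLD to a self-affine tiling whose expansion is a power of \(L\). By \cite{Kwa16}, every conjugate of maximal modulus of an eigenvalue of such an expansion is itself an eigenvalue. So \(\lambda\) and \(\mu\) would be eigenvalues on \(E\), contrary to (i).

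Conditions (N) and (I) persist under positive powers, simultaneous inversion or transposition, and passage to invariant subquotients. By (N), the Skolem--Mahler--Lech theorem takes the following form, on \(V\), \(E\) or their duals.
\begin{itemize}
\item[(SML)] If \(L^nv\) lies in a given subspace for infinitely many \(n \in \Z\), then it does so for all \(n \in \Z\). The same holds for \(M\).
\end{itemize}

\subsection{A Diophantine lemma}
We use Evertse's theorem \cite[Theorem 1]{Eve84} in the following form. Let \(S\) be a finite set of places of a number field, including the infinite ones. Consider projective points \(x = (x_0 : \cdots : x_k)\) with \(S\)-integer coordinates, \(\sum x_i = 0\) and no vanishing proper subsum. Only finitely many of them satisfy \(\prod_i \prod_{w \in S} |x_i|_w \leq H(x)^{1/2}\), where \(H\) is the height.

\begin{lemma}\label{lem:dioph}
Let \(L\) and \(M\) be automorphisms of a finite-dimensional rational space \(V\), satisfying \textup{(N)} and \textup{(I)}. Let \(V'\) be an \(L\)-invariant subspace, \(\Gamma\) a lattice of \(V\) and \(v \in V\). Suppose that, for fixed \(r\) and \(C\) and infinitely many \(n \geq 1\),
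\[
M^nv \equiv \sum_{i=1}^r L^{k_i}d_i \pmod{V'}
\]
with \(k_i \geq 0\), \(d_i \in \Gamma\) and \(\|d_i\| \leq n^C\), all depending on \(n\). Then \(v \in V'\).
\end{lemma}

\begin{proof}
We use induction on \(r\). Put \(T = \max(n,k_1,\ldots,k_r)\) and pass to a subsequence with \(n/T \to t\) and \(k_i/T \to t_i\). Over a number field containing all eigenvalues, split each side into generalised eigenvectors, of the forms \(\mu^n v_\mu(n)\) and \(\lambda^{k_i} d_{i,\lambda}(n)\). The coordinates of \(v_\mu(n)\) and \(d_{i,\lambda}(n)\) have bounded denominators and conjugates of size \(T^{O(1)}\). Choose \(S\) so that they are \(S\)-integers and the eigenvalues are \(S\)-units. Let \(\ell(\alpha) = (\log|\alpha|_w)_{w \in S}\), and give the terms the weights \(t\ell(\mu)\) and \(t_i\ell(\lambda)\).

Apply a rational functional vanishing on \(V'\). Along a subsequence, the non-zero terms split in a fixed way into minimal vanishing subsums. By Evertse's theorem each has height \(T^{O(1)}\), so its terms have equal weight. Doing this for a basis of such functionals shows that the congruence holds separately for the terms of each weight.

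If \(t=0\), the terms of weight zero give a congruence of the original form, involving only those \(i\) with \(t_i=0\), and induction applies. Let \(t>0\). By (N), distinct \(\mu\) have distinct non-zero weights. The map \(\ell\) sends the \(S\)-units onto a discrete group, with finite kernel, so \(t_i\ell(\lambda) = t\ell(\mu)\) forces \(\lambda^a = \mu^b\) for some \(a,b \geq 1\). Apply \(1-\sum \Pi^L_\lambda\), summed over these \(\lambda\), to the congruence of weight \(t\ell(\mu)\). This operator preserves \(V' \otimes \C\), kills the right side and, by (I), fixes the left. Hence \(M^nv \in V'\) for infinitely many \(n\), and (SML) gives \(v \in V'\).
\end{proof}

\section{The Meyer property}\label{sec:meyer}

\subsection{Hyperbolicity}
For a \(\Q\)-linear map \(\theta \colon V \to \C\), let \(\omega_\theta(R)\) be the supremum of \(|\theta(\gamma-\gamma')|\) over points \(\gamma,\gamma'\) of a pattern in \(\Omega\) with \(|\gamma-\gamma'| \leq R\). Following ancestors in \(\cP_L\), each such difference is a sum \(\sum_{k<n} L^kd_k\) with \(n = O(\log R)\) and the \(d_k\) in a fixed finite set. In the other direction, subset sums in Lemma \ref{lem:pump}(1) give \(\sum_{k<n} \|\theta L^{pk}\| \leq C\omega_\theta(C^n)\) for a constant \(C\). By the Jordan form,
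\[
\omega_\theta = O(1) \iff \theta L^k \to 0, \qquad \omega_\theta = O(\log R) \iff \sup_{k \geq 0} \|\theta L^k\| < \infty .
\]
These conditions define spaces \(\Theta^s \subseteq \Theta^b\), which are thus the same for \(L\) and \(M\).

\begin{proposition}\label{prop:hyperbolic}
Neither \(L\) nor \(M\) has an eigenvalue of modulus \(1\) on \(V\), and they have the same unstable subspace \(U \subseteq V_\R\).
\end{proposition}

\begin{proof}
It suffices to show that \(\Theta^s = \Theta^b\), since \(U\) is then the annihilator of \(\Theta^s\). Suppose not. We will find a quotient of \(E\) in which the two kinds of supertile have nearly the same shape, and compare return vectors there.

\emph{Step 1: self-affine distributions.} Choose a basis \(\theta_1,\ldots,\theta_k\) of \(\Theta^b\) modulo \(\Theta^s\) consisting of eigenvectors for \(L\). Let \(\theta\) be one of them, with \(\theta L = \zeta\theta\), so \(|\zeta|=1\) and \(\zeta \neq 1\). By \cite{Sol07}, we may assume that \(\cP_L\) is MLD to a self-affine tiling \(\mathcal T\) with expansion \(L\). Its substitution is primitive, its tiles have null boundaries \cite{Pra99} and its hull is uniquely ergodic \cite{Sol97}. After collaring, each tile \(t\) has a marked point \(\gamma_t \in \cP_L\) whose position relative to \(t\) depends only on its type.

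Put \(f_0 = \theta(\gamma_t) + h(t)\) on \(t\), where \(h\) depends only on the type, and \(f_n(x) = \zeta^{-n}f_0(L^nx)\). The restriction of \(f_1-f_0\) to a tile depends only on its type. We can choose \(h\) so that each of these restrictions has mean zero: this amounts to inverting \(1-\zeta^{-1}\Pi\) for a primitive stochastic matrix \(\Pi\). Then the functions \(f_{n+1}-f_n\) are uniformly bounded, with mean zero on each tile of \(L^{-n}\mathcal T\). So \(f_n\) converges to a distribution \(\phi\) with the following properties:
\begin{itemize}
\item \(\phi \circ L = \zeta\phi\);
\item the derivatives of \(\phi\) are pattern equivariant, meaning that their restriction to a ball is determined by the patch of \(\cP_L\) on a fixed neighbourhood of that ball;
\item \((\phi * \psi)(\gamma) = \theta(\gamma) + O(1)\) on \(\cP_L\), for any test function \(\psi\) of integral \(1\).
\end{itemize}

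\emph{Step 2: spectral measures.} A pattern equivariant distribution \(g\) has a spectral measure \(\rho_g\), such that \(|g*\psi|^2\) has mean \(\int |\hat\psi|^2 d\rho_g\). By repetitivity, \(\rho_g = 0\) only if \(g=0\). Define \(\nu_\phi = (2\pi|\xi|)^{-2}\sum_j \rho_{\partial_j\phi}\) on \(E \setminus \{0\}\). For a homogeneous polynomial \(p\) of degree at least \(2\), the spectral measure of \(p(\partial)\phi\) is \(|p(2\pi i\xi)|^2\nu_\phi\). It follows that \(\nu_\phi\) is invariant under the transpose \(L'\) of \(L\). It is non-zero, since otherwise \(\phi\) would be affine, hence zero, and \(\theta\) would lie in \(\Theta^s\).

Let \(\phi_j\) correspond to \(\theta_j\) and put \(\nu_L = \sum_j \nu_{\phi_j}\). Construct distributions \(\phi_j^M\) and a measure \(\nu_M\) from \(M\) in the same way. By local isomorphism, the \(\phi^M_j\) can be transported to \(\cP_L\), up to additive constants. Each \(\phi_j\) differs from a linear combination of them by a distribution \(\delta\) with \(\delta*\psi\) bounded. Thus \(\int |e^{2\pi i\langle \xi,x\rangle}-1|^2 |\hat\psi|^2 d\nu_\delta\) is bounded in \(x\). Averaging over \(x\), we see that \(\nu_\delta\) has finite mass near the origin. Therefore, on \(B_1 \setminus \{0\}\),
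\begin{equation}\label{eq:compare}
\nu_L \leq C\nu_M + \nu_0 \quad \text{and} \quad \nu_M \leq C\nu_L + \nu_0
\end{equation}
for a constant \(C\) and a finite measure \(\nu_0\).

Let \(\sY_L\) be the smallest finite union of linear subspaces carrying \(\nu_L\), and likewise \(\sY_M\). By \eqref{eq:compare} and Borel--Cantelli, \(\nu_M\)-almost every \(\eta\) has \(M'^{-n}\eta \in \sY_L\) for all large \(n\), and so \(\eta \in \sY_L\) by (SML). By symmetry, \(\sY_L = \sY_M\). Let \(Y \neq 0\) be a maximal subspace in this union. The maximal subspaces are permuted by \(L'\) and \(M'\), so each is preserved, by (SML). Put \(\bar E = E/Y^\perp\).

\emph{Step 3: comparing shapes.} We claim that there are pairs \(m,n \to \infty\) along which, on \(\bar E\), the norm of \(L^{-m}M^n\) is \(n^{O(1)}\) and the norm of its inverse tends to zero.

Let \(e^\alpha\) and \(e^\beta\) be the least moduli of eigenvalues of \(L'\) and \(M'\) on \(Y\). Let \(Y_1 \subsetneq Y\) be the spectral subspace of \(M'\) for the eigenvalues of larger modulus. By minimality of \(\sY_L\), there are compact sets \(O_1,\ldots,O_{\dim Y} \subseteq Y \setminus Y_1\) of positive \(\nu_L\)-measure such that any choice of \(\xi_i \in O_i\) is a basis of \(Y\). Let \(O\) be their union. Given \(\epsilon>0\), choose a compact \(O' \subseteq Y \setminus Y_1\) so that
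\[
X = (Y \setminus Y_1) \setminus \bigcup_{n \in \Z} M'^nO'
\]
has \(\nu_M\)-measure at most \(\epsilon\) in a fundamental domain of \(M'\). The sets \(L'^{-m}O\), \(0 \leq m \leq T\), have bounded overlap and are covered by \(O(T)\) such domains. By \eqref{eq:compare},
\[
\sum_{m \leq T} \nu_L\{\xi \in O \mid L'^{-m}\xi \in X\} \leq C'(\epsilon T + 1),
\]
with \(C'\) independent of \(\epsilon\). Also \(\nu_L\{\xi \in O \mid L'^{-m}\xi \in Y_1\} \to 0\), by (SML). So, for small \(\epsilon\), there are infinitely many \(m\) for which we can write \(L'^{-m}\xi_i = M'^{-n_i}\eta_i\) for every \(i\), with \(\xi_i \in O_i\) and \(\eta_i \in O'\).

Comparing norms gives \(n_i \geq n - O(\log m)\), where \(n = \lfloor \alpha m/\beta \rfloor\). Hence \(M'^nL'^{-m}\) has norm \(m^{O(1)}\) on \(Y\). In particular \(\beta^{-1}\log|\det M'|_Y| \leq \alpha^{-1}\log|\det L'|_Y|\), and by symmetry this is an equality. So the determinant of \(M'^nL'^{-m}|_Y\) is bounded below, and its inverse also has norm \(m^{O(1)}\). Transposing, and lowering \(m\) by a large multiple of \(\log m\), proves the claim.

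\emph{Step 4: comparing return vectors.} Let \(p\) run over a basis of the homogeneous polynomials of a large degree that vanish on the other maximal subspaces of \(\sY_L\), and put \(g = (p(\partial)\phi_j)_{p,j}\). This is pattern equivariant, and \(g \circ L\) is the image of \(g\) under a constant invertible matrix. Its total spectral measure is carried by \(Y\) and by no smaller subspace. So \(g\) descends to \(\bar E\), where it has no vanishing directional derivative. By repetitivity there is \(R_0\) such that no directional derivative vanishes on a ball of radius \(R_0\) in \(\bar E\). Let
\[
\Lambda = \{u \in \bar E \mid g(\cdot + u) = g \text{ on the open ball of radius } R_0+2\}.
\]
This set is relatively dense. It has no accumulation point, since arbitrarily short local periods would give a vanishing derivative. Its patches are determined by those of \(\cP_L\). So it is an FLC Delone set.

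Let \(r \in \Ret_M\), with image \(\bar r\) in \(\bar E\). By \eqref{eq:agree} and local isomorphism, for large \(n\) the distribution \(g\) agrees with its translate by \(M^n\bar r\) on a translate of \(M^nB_1\). For \(m,n\) as in Step 3, it follows that \(g\) agrees with its translate by \(u_n = L^{-m}M^n\bar r\) on a ball whose radius tends to infinity. So \(u_n \in \Lambda - \Lambda\), and \(u_n\) is a sum of \(n^{O(1)}\) vectors from a fixed finite set. It therefore lies in a fixed lattice of \(V/(V \cap Y^\perp)\), with norm \(n^{O(1)}\) there. Lemma \ref{lem:dioph}, applied to \(M^n\bar r = L^mu_n\), gives \(\bar r=0\). This is impossible for all \(r\), since \(\Ret_M\) is relatively dense.
\end{proof}

\subsection{Digit sets in the wrong base}
Let \(V_1 \neq 0\) be invariant and \(U_1 = U \cap (V_1)_\R\). A rational functional on \(V_1\) that vanishes on \(U_1\) is zero. Indeed, the intersection of the \(L\)-iterates of its kernel has a quotient with no expanding eigenvalue.

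Call \(D \subseteq V_\R\) \textbf{thick along \(U_1\)} if some bounded neighbourhood of \(D\) contains translates of arbitrarily large balls of \(U_1\). If \(D\) is not thick then, for every \(r\), each sufficiently large translated ball of \(U_1\) has a point at distance more than \(r\) from \(D\). So a finite union of sets that are not thick is not thick.

\begin{proposition}\label{prop:thick}
Let \(\cA\) be a pattern supported in \(V\) and fixed by a substitution with expansion \(M\), and let \(D\) be a locally derivable subset of \(\cA\). Let \(F \ni 0\) be a finite set generating an \(L\)-invariant lattice \(\Gamma_1\) of \(V_1\). If \(D\) contains a translate of \(C_k(L,F)\) for every \(k\), then \(D\) is thick along \(U_1\).
\end{proposition}

\begin{proof}
Write \(v = v^u+v^s\) for the hyperbolic splitting of \(M\). Each point of \(\cA\) is a sum \(\sum M^kd_k\) with the \(d_k\) in a finite subset of \(V\). So \(\cA\) lies in a lattice \(\Gamma\) of \(V\), and its stable parts lie in a closed ball \(B^s\) about the origin.

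Let \(\chi \in \Gamma^*\) be non-zero on \(V_1\), and put \(\theta_n(v) = \chi((M^{-n}v)^u)\) on \((V_1)_\R\). We claim that
\begin{equation}\label{eq:product}
\prod_{k \geq 0} \Big| \frac{1}{\#F} \sum_{d \in F} e^{2\pi i\theta_n(L^kd)} \Big| \longrightarrow 0 \quad \text{as } n \to \infty .
\end{equation}
Let \(w_k\) be a point of \(\Gamma_1^*\) nearest to \(\theta_nL^k\). If the claim fails then, along a subsequence and for each \(\delta>0\), there are boundedly many \(k\) with \(\|\theta_nL^k - w_k\| > \delta\). Taking \(\delta\) small, the bounded vectors \(e_k = w_{k+1} - w_kL \in \Gamma_1^*\) vanish for all but boundedly many \(k\). For large \(n\) we have \(w_0=0\), and so \(w_k = wL^k\) for large \(k\), where \(w = \sum_k e_kL^{-k-1}\). As \((\theta_n - w)L^k\) is bounded, \(\theta_n-w\) vanishes on \(U_1\). On \(U_1\) we have \(\theta_n = \chi M^{-n}\), and \(\chi M^{-n} - w\) is rational. Therefore
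\[
\chi M^{-n} = \sum_k e_kL^{-k-1} \quad \text{on } V_1.
\]
Lemma \ref{lem:dioph}, for the inverse transposes on \(V_1^*\), gives \(\chi|_{V_1} = 0\). This contradiction proves \eqref{eq:product}.

Take a random point \(\gamma\) of a translate of \(C_{k(n)}(L,F)\) in \(D\), with independent uniform digits. The Fourier coefficients of the law of \((M^{-n}\gamma)^u\) on \(V_\R/\Gamma\) have the partial products of \eqref{eq:product} as their moduli. If \(k(n)\) grows quickly, every limit of these laws is thus invariant under the subtorus defined by \(V_1\).

For a point \(\gamma'\) of type \(q\), let \(X_q(n)\) be the set of vectors \((M^{-n}\gamma - \gamma')^u\), where \(\gamma\) runs over its \(n\)th descendants in \(D\). These sets depend only on \(q\) and \(n\), and are uniformly bounded. Along a subsequence they converge to compact sets \(X_q\). Since \(\gamma'^u \equiv -\gamma'^s\) modulo \(\Gamma\), a limit law along this subsequence is carried by the image of \(\bigcup_q X_q + B^s\). So \(\bigcup_q X_q + B^s + \Gamma\) contains a translate of \((V_1)_\R\). By Baire's theorem, some \(X_q\) contains a translated ball of \(U_1\).

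Let \(D^+\) consist of \(D\) and all ancestors of its points. For every \(j\), the set \(M^j(\gamma'^u + X_q)\) is within a fixed distance of \(D^+\). So \(D^+\) is thick. But, by considering types, \(D^+\) is covered by finitely many sets \(M^{-k}(D-d)\). Hence \(D\) is thick.
\end{proof}

\begin{theorem}\label{thm:meyer}
The natural map \(V_\R \to E\) restricts to an isomorphism on \(U\). Its kernel \(E^\star\) is the stable subspace of both \(L\) and \(M\).
\end{theorem}

\begin{proof}
The map is onto and kills both stable subspaces, so it suffices to show that \(\dim U \leq \dim E\). By Lemma \ref{lem:pump}(1) and local isomorphism, Proposition \ref{prop:thick} applies to \(D = \cP_M\) and \(V_1 = V\), with a power of \(L\). So, for large \(R\), some ball of radius \(R\) in \(V_\R\) contains at least a constant times \(R^{\dim U}\) points of \(\cP_M\). By uniform discreteness in \(E\), it contains \(O(R^{\dim E})\) of them.
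\end{proof}

We now write \(V_\R = E \oplus E^\star\), and \(\gamma^\star\) for the second component of \(\gamma \in V\). Call a pattern space \textbf{admissible} if all differences between points of any one of its patterns lie in a fixed lattice of \(V\) and have uniformly bounded \(\star\)-image. Stable parts of points of \(\cP_L\) are bounded, so \(\Omega\) is admissible. Its patterns are therefore Meyer sets. Theorem \ref{thm:meyer} also gives the claim about Pisot families in Theorem \ref{thm:A}.

For an invariant subspace \(V_j\) we write \(E_j\) for its real span in \(E\), so \((V_j)_\R = E_j \oplus E_j^\star\). If \(V_j \neq V\) then \(E_j \neq E\). A subset of a pattern in an admissible space is within bounded distance of \(E_j\) if and only if it meets only finitely many cosets of \(V_j\).

\section{Thin subsets of doubly substitutional patterns}\label{sec:thin}

In this section, \(\Xi\) is an admissible pattern space, not necessarily minimal. We assume that it is both \(L\)-sub and \(M\)-sub, with substitutions that preserve the property of being supported in \(V\). As \(L^p-1\) and \(M^p-1\) are invertible on \(V\), the fixed points of Lemma \ref{lem:fixed} are supported in \(V\).

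Let \(\cA \mapsto D(\cA)\) be a local rule selecting a subset of each \(\cA \in \Xi\). Call \(D(\cA)\) \textbf{thin} if no \(\cA'\) in the hull of \(\cA\) has \(D(\cA')\) relatively dense. Call a set \textbf{degenerate} if it lies in finitely many cosets of proper invariant subspaces of \(V\). By compactness, degeneracy of \(D(\cA)\) depends only on the LI-class of \(\cA\).

With only one substitution, a thin set may resemble a Sierpi\'nski gasket or a geometric progression. A second one rules out both.

\begin{theorem}\label{thm:thin}
If \(D(\cA)\) is thin then it is degenerate.
\end{theorem}

\begin{proof}
We use induction on the number of LI-classes in the hull of \(\cA\) on which the rule selects a non-empty set. We may assume that \(\sigma_L\cA = \cA\) and \(D = D(\cA) \neq \emptyset\). Let \(b\) be the radius of the rule.

\emph{Step 1: minimal pieces are flat.} Choose \(\cA^0\) in the hull of \(\cA\) with \(D^0 = D(\cA^0) \neq \emptyset\), and with minimal set of patches subject to this. Any pattern in its hull with non-empty selection is LI to it. By compactness, each patch of \(\cA^0\) occurs within bounded distance of every point of \(D^0\).

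Take a fixed point of a power of \(\sigma_L\) in this LI-class, and let \(V_1\) be the span of its return set. Then \(D^0\) meets finitely many cosets of \(V_1\), say \(s\). By Lemma \ref{lem:pump}(1), it also contains translates of all \(C_k(L^p,F)\), for some \(F \ni 0\) generating an \(L\)-invariant lattice of \(V_1\). The same holds for \(M\), with some \(V_1'\) and \(F'\). The sets \(C_k(M^p,F')\) meet at most \(s\) cosets of \(V_1\), which forces \(M^{pk}F' \subseteq V_1\) for large \(k\). So \(V_1' \subseteq V_1\). By symmetry \(V_1 = V_1'\), and this subspace is invariant.

By Proposition \ref{prop:thick} (or trivially, if \(V_1=0\)) and passage to a limit of translates, we may assume that \(D^0\) is at finite Hausdorff distance from \(E_1\). Thinness gives \(V_1 \neq V\). A patch showing all \(s\) cosets occurs near each point of \(D^0\). So there is \(R_0\) such that, for \(\gamma \in D^0\), every point of \(\gamma + E_1\) is within \(R_0\) of \(D^0 \cap (\gamma+V_1)\).

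\emph{Step 2: flat pieces propagate.} Let \(D_R\) be the set of \(\gamma \in D\) for which \(\cA[\gamma,R]\) is not a patch of \(\cA^0\). This rule selects nothing from \(\cA^0\), so each \(D_R\) is degenerate by induction. Note that
\begin{equation}\label{eq:few}
\text{if } \gamma \in D \setminus D_R, \text{ then } D \cap (\gamma + B_{R-b}) \text{ meets at most } s \text{ cosets of } V_1.
\end{equation}
Put \(R_1 = 2R_0+b+1\). Choose proper invariant subspaces \(V_j\), with \(j\) in a finite index set \(\mathcal J\) not containing \(1\), and \(\rho \geq c\) such that \(D_{R_1} + B_{R_0}\) is within \(\rho\) of \(\bigcup_{j \in \mathcal J} E_j\). Call a point \textbf{far} if its distance to this union exceeds \(\rho\). Using Step 1 repeatedly, in steps of length at most \(1\), we obtain:
\begin{itemize}
\item[\((*)\)] a path of far points in \(\gamma+E_1\) that starts at \(\gamma \in D\) stays within \(R_0\) of \(D \cap (\gamma+V_1)\).
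\end{itemize}

\emph{Step 3: crowded points.} Let \(s' = 2^{\#\mathcal J}s\). Call \(\gamma \in D\) \textbf{\(r\)-crowded} if the far points of \(D \cap (\gamma+B_r)\) meet more than \(s'\) cosets of \(V_1\). We claim that the \(r\)-crowded points lie in finitely many cosets of proper invariant subspaces \emph{containing \(V_1\)}.

Put \(R_2 = 2r+2R_0+b\). Enlarge \(\mathcal J\) to a finite \(\mathcal J'\) so that \(D_{R_2}\) is within bounded distance of \(\bigcup_{j \in \mathcal J'} E_j\). For \(I \subseteq \mathcal J'\) let \(V_I = \bigcap_{j \in I} V_j\), with \(V_\emptyset = V\). If the claim fails, there are \(r\)-crowded points \(\gamma_n\) that are pairwise incongruent modulo each proper subspace of the form \(V_I+V_1\). Pass to a subsequence so that, for each \(j \in \mathcal J'\), either \(\dist(\gamma_n,E_j) \to \infty\) or \(\gamma_n\) stays in one coset of \(V_j\). Let \(I\) be the set of indices of the second kind. Then \(V_I+V_1 = V\). Hence \(E_I+E_1 = E\), and \(E_1 \not\subseteq E_j\) for \(j \in I\).

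By FLC we may assume that there are fixed \(\delta_0,\ldots,\delta_{s'} \in B_r\), distinct modulo \(V_1\), with each \(\gamma_n+\delta_l\) a far point of \(D\). Choose \(w_l \in E_1\), independent of \(n\), with \(\gamma_n+\delta_l - w_l \in E_I\). Then
\[
\dist(\gamma_n+\delta_l-w_l+u, E_j) = \dist(u,E_j) \quad \text{for } u \in E_1, \ j \in I.
\]
The complement in \(E_1\) of the \(E_j\), \(j \in I \cap \mathcal J\), has at most \(2^{\#\mathcal J}\) components, all cones. One of them contains \(w_l\) for more than \(s\) indices \(l\). Choose \(u\) in it, outside every \(E_j\) with \(j \in I\). For these \(l\) and large \(T\), we can join \(w_l\) to \(Tu + w_l - w_0\) in \(E_1\) while keeping distance more than \(\rho\) from the \(E_j\), \(j \in I \cap \mathcal J\). To do so, move radially to \(Tw_l\), follow the dilate of a fixed path to \(Tu\), and finish with a segment.

For large \(n\), the translates of these paths by \(\gamma_n+\delta_l-w_l\) consist of far points. By \((*)\), \(D\) meets more than \(s\) cosets of \(V_1\) within distance \(r+R_0\) of \(\gamma_n + Tu - w_0\). By \eqref{eq:few}, the points concerned lie in \(D_{R_2}\). But, taking first \(T\) and then \(n\) large, they are arbitrarily distant from every \(E_j\), \(j \in \mathcal J'\). This contradiction proves the claim.

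\emph{Step 4: what remains is sparse.} Refine the type of \(\gamma \in \cA\) by recording \(\gamma+V_j\) for those \(j \in \mathcal J\) with \(\dist(\gamma,E_j) \leq \rho\). If a point is at distance more than \(\rho\) from \(E_j\), then so are its descendants. So the refined types still form a finite graph as before, and they determine whether a point is far.

Call a type \textbf{prolific} if, for some \(k\), its far \(k\)th descendants in \(D\) meet more than \(s'\) cosets of \(V_1\). A single map \(v \mapsto L^kv+d\) takes all points of such a type to \(r\)-crowded points, for some \(r\). By Step 3, the points of prolific type lie in finitely many cosets of proper invariant subspaces containing \(V_1\).

Given a far \(\gamma \in D\), follow its ancestors up to the first, \(\gamma_n\), that has prolific type or lies in \(B_{2c}\). Let \(q\) be the type of one of \(\gamma_0,\ldots,\gamma_{n-1}\). Any two loops at \(q\) of equal length induce the same affine map of \(V/V_1\). Otherwise, concatenating \(k-1\) copies of one with a single copy of the other, in any position, and then descending to the type of \(\gamma\) would produce \(k\) distinct cosets. This would make \(q\) prolific.

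So all loops at \(q\) have a common fixed point \(a_q\) in \(V/V_1\). A part of our path that runs from \(q\) to \(q'\) within a strongly connected component must then act as \(v \mapsto a_{q'} + L^k(v-a_q)\). The path passes through boundedly many components, so modulo \(V_1\) the vector \(\gamma - L^n\gamma_n\) is a sum of boundedly many terms \(L^kd\), with \(d\) in a fixed finite set. Including the points that are not far, we conclude that
\begin{equation}\label{eq:sparse}
D \subseteq \bigcup_{i=1}^m (\sS + V_i''), \qquad \sS = \Big\{ \sum_{l=1}^{r} L^{k_l}d_l \ \Big| \ k_l \geq 0, \ d_l \in F'' \Big\},
\end{equation}
for some \(r\), a finite \(F'' \subseteq V\) and proper invariant subspaces \(V_i''\).

\emph{Step 5: pumping with \(M\).} Let \(\cA'\) be LI to \(\cA\) and fixed by a power of \(\sigma_M\). By Lemma \ref{lem:pump}(2), each \(\gamma \in D(\cA')\) has some \(a\) in a fixed finite subset of \(V\) such that all \(\gamma(n) = a + M^{pn}(\gamma-a)\) lie in \(D(\cA')\). Any finite set of these has a translate in \(D\). By \eqref{eq:sparse} and compactness, we can colour \(\N\) with the indices \(i\) so that \(\gamma(n) - \gamma(n') \in \sS - \sS + V_i''\) whenever \(n\) and \(n'\) both have colour \(i\). Fix \(n'\) in an infinite colour class. Lemma \ref{lem:dioph} gives \(\gamma - a \in V_i''\). So \(D(\cA')\) is degenerate, and hence so is \(D\).
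\end{proof}

\section{Rigidity}\label{sec:rigidity}

\subsection{The internal space}
Let \(V_f = V \otimes \mathbb A_f\), where \(\mathbb A_f\) is the ring of finite adeles. The closures \(\hat\Gamma\) of lattices \(\Gamma\) of \(V\) are compact open subgroups, and form a neighbourhood base at zero. Our \textbf{internal space} is \(H = E^\star \times V_f\), on which \(L\) and \(M\) act. We use the same symbol for \(\gamma \in V\) and its image in \(H\). The group \(V\) is discrete and cocompact in \(E \times H\). It is dense in \(H\), since no non-zero rational functional vanishes on \(U\). So we have a cut and project scheme, and \(E\) acts minimally on \(\mathbb X = (E \times H)/V\).

Let \(\Sigma \subseteq \Omega \times H\) be the closure of \(\{(\cP_L - \gamma,\gamma) \mid \gamma \in V\}\), with fibres \(\Sigma_h \subseteq \Omega\). These are non-empty and satisfy
\begin{equation}\label{eq:fibres}
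\Sigma_{h+\gamma} = \Sigma_h - \gamma, \qquad \sigma_L(\Sigma_h) = \Sigma_{Lh}.
\end{equation}
Over a compact subset of \(H\), all these patterns lie in one discrete subset of \(E\). So convergence in \(\Sigma\) means eventual equality on each ball.

The product of a uniformly recurrent point with a point of a group rotation is uniformly recurrent \cite[Chapter 9]{Fur81}. So the \(E\)-orbit closure of \((\cP_L,0)\) in \(\Omega \times \mathbb X\) is minimal. As \(\Sigma\) is its cross-section over \(H\), each \(V\)-orbit in \(\Sigma\) visits each non-empty open set at a relatively dense set of times. Every pattern of \(\Omega\) supported in \(V\) lies in some fibre, and using it in place of \(\cP_L\) merely translates \(\Sigma\). In particular, statements about \(L\) below have counterparts for \(M\).

Let \(N\) be the closed group of translations of \(H\) that preserve \(\Sigma\). By minimality, \(\Sigma_h\) meets \(\Sigma_{h'}\) if and only if \(h-h' \in N\). Let \(\cK \subseteq \Gamma_L\) be the group of periods of \(\cP_L\); admissibility gives \(\cK^\star = 0\). Put \(N_L = \bigcap_{n \geq 0} L^n\hat\Gamma_L\), and likewise \(N_M\). At each prime \(p\), the group \(N_L\) spans the part of \(V \otimes \Q_p\) on which the eigenvalues of \(L\) are \(p\)-adic units.

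\begin{lemma}\label{lem:N}
We have \(N = N_L + \overline{\cK} = N_M + \overline{\cK}\).
\end{lemma}

\begin{proof}
On \(\hat\Gamma_L\), the maps \(L^{j!}\) converge to a projection \(\pi\) onto \(N_L\). For \(r \in \Ret_L\) we have \(\cP_L - L^{j!}r \to \cP_L\), so \(\pi r \in N\). Hence \(N_L + \overline\cK \subseteq N\). Conversely, let \(\gamma_n \to h\) and \(\cP_L - \gamma_n \to \cP_L\). By Theorem \ref{thm:walton}(3), for each \(k\) we eventually have \(\gamma_n \in L^k\Ret_L + \cK\). So \(h \in N_L + \overline\cK\).
\end{proof}

For an invariant subspace \(V' \supseteq \cK\), define the subspace
\[
J(V') = \overline{V'} + \Q N = \overline{V'} + \Q N_L = \overline{V'} + \Q N_M
\]
of \(H\). The quotient \(H/J(V')\) is the product of \(E^\star/E'^\star\) with finitely many \(p\)-adic vector spaces, and both \(L\) and \(M\) contract it. We have \(V \cap J(V') = V'\), since on the quotient of the first by the second all eigenvalues of \(L\) would be expanding units. In particular, \(J(V')\) is null and nowhere dense if \(V' \neq V\).

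\subsection{The rigidity theorem and its consequences}
For each colour \(a\), let the \textbf{window} \(W_a \subseteq H\) be the set of \(h\) for which some pattern in \(\Sigma_h\) has a point of colour \(a\) at the origin. It is compact and \(N\)-invariant.

\begin{theorem}\label{thm:rigidity}
There are finitely many invariant subspaces \(V_j \supseteq \cK\) with the following properties.
\begin{enumerate}
\item Each \(E/E_j\) has dimension at least \(2\), and powers of \(L\) and \(M\) induce a pair of lattice or unit type on it.
\item Each \(W_a\) is the closure of its interior, and \(\partial W_a\) lies in finitely many cosets of the \(J(V_j)\).
\item For each pattern in \(\Sigma_h\), the set \(\Lambda_a\) of its points of colour \(a\) satisfies
\[
\{\gamma \in V \mid h+\gamma \in \mathrm{int}\, W_a\} \subseteq \Lambda_a \subseteq \{\gamma \in V \mid h+\gamma \in W_a\}.
\]
\end{enumerate}
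In lattice type, \(V/V_j\) is the rational span of the lattice; in unit type, it is the field.
\end{theorem}

We first deduce the results of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:A}]
The pattern \(\cP\) is MLD to a translate of a pattern in some \(\Sigma_h\), which is a regular model set by (2) and (3). Almost every \(\Sigma_h\) is a single pattern. So the factor map \(\Omega \to \mathbb X/N\) defined by \(\Sigma\) is almost everywhere one-to-one, and the spectrum is pure point. The remaining claims were proved in Section \ref{sec:meyer}.
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{thm:B}]
If the pair is not exceptional then there are no \(V_j\), so the windows are compact and open. Then \(E^\star=0\), and the windows are invariant under \(\hat\Gamma\) for some lattice \(\Gamma\) of \(V\). This is a full rank lattice of periods in \(E = V_\R\).
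\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Pass again to an MLD pattern, supported on \(\Ret_L\). This does not change \(N\), and the windows now lie in \(E^\star \times \hat\Gamma_L\) and are \(N_L\)-invariant. Under either hypothesis, each \(V_j\) is zero. So, unless \(\cP\) is fully periodic, the pair itself has lattice or unit type after taking powers, and the windows have finite boundary in \(E^\star \times \hat\Gamma_L/N_L\). In lattice type this group is \(\varprojlim \Gamma_L/L^n\Gamma_L\). In unit type \(V \cong K\) and \(N_L = \hat\Gamma_L\), so the group is \(\R\). Finally, independence requires \(K\) to have unit rank at least \(2\), so if it is cubic then it is totally real.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigidity}}
Let \(\Xi\) be the set of all translates of pairs \((\cP',\cP'') \in \Sigma_h \times \Sigma_h\), for \(h \in H\). We regard a pair as one pattern, by superposition. Then \(\Xi\) is admissible, and it is compact because \(V\) is cocompact in \(E \times H\). By \eqref{eq:fibres} it is \(L\)-sub, and likewise it is \(M\)-sub. So Section \ref{sec:thin} applies.

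By Theorem \ref{thm:walton}(2), \(\Xi\) has finitely many minimal subsets. So there is \(R_0\) such that each pair in a minimal subset is either diagonal or \textbf{separated}, meaning that its two patterns agree on no ball of radius \(R_0\). Let \(\kappa\) be the largest number of pairwise separated patterns in \(\Sigma_h\). This is finite. By translating and taking limits, it does not depend on \(h\).

Let \(\rho_0\) be a covering radius for the patterns of \(\Omega\), and \(R = R_0+\rho_0+1\). The \textbf{interface} \(D(\cA)\) of a pair \(\cA = (\cP',\cP'')\) is the set of \(\gamma \in \cA\) such that \(\cP'\) and \(\cP''\) agree on some ball of radius \(R_0\) inside \(\gamma+B_R\), but not on all of \(\gamma+B_R\). At distance more than \(\rho_0\) from the interface, the truth of the statement
\begin{equation}\label{eq:match}
\cP'[x,R_0] = \cP''[x,R_0]
\end{equation}
is locally constant in \(x\). Pairs in minimal subsets have empty interface. So every interface is thin, and thus degenerate by Theorem \ref{thm:thin}. Interfaces are \(\cK\)-periodic, so cosets of subspaces not containing \(\cK\) can be omitted from their covers.

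Define
\[
\sC(h) = \{\cP'[0,R] \mid \cP' \in \Sigma_h\}, \qquad Z = \{h \in H \mid \#\sC(h) > \kappa\}.
\]
We always have \(\#\sC(h) \geq \kappa\), and \(\sC(h') \subseteq \sC(h)\) for \(h'\) near \(h\). So \(Z\) is closed, \(\sC\) is locally constant off \(Z\), and \(\partial W_a \subseteq Z\). Both \(\sC\) and \(Z\) are \(N\)-invariant.

\begin{lemma}\label{lem:Z}
\begin{enumerate}
\item The set \(Z\) lies in a locally finite union of cosets of finitely many \(J(V')\), with \(V' \neq V\).
\item If \(p \in \sC(z)\), then each neighbourhood of \(z\) has a non-empty open subset on which \(p \in \sC(h)\). Hence, for \(z \in Z\), the function \(\sC\) is not constant on any dense open subset of a neighbourhood of \(z\).
\end{enumerate}
\end{lemma}

\begin{proof}
(1) There is \(\rho_1\) such that, for each \(z \in Z\), some pair from \(\Sigma_z\) has interface meeting \(B_{\rho_1}\). Otherwise we could find \(\kappa+1\) patterns in a fibre, with distinct \(R\)-patches at the origin, whose interfaces all miss an arbitrarily large ball. Then \eqref{eq:match} would fail throughout a slightly smaller ball, for each pair. After bounded translations, a limit would give \(\kappa+1\) pairwise separated patterns in a fibre.

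Choose representatives \(\cA_i \in \Sigma_{h_i} \times \Sigma_{h_i}\) of the finitely many LI-classes of \(\Xi\). Given \(z \in Z\), there are \(\gamma \in V \cap B_{\rho_1}\) and a pair \(\cA\) from \(\Sigma_{z+\gamma}\) with \(0 \in D(\cA)\). Only finitely many \(\gamma\) arise for \(z\) in a compact set. For some \(i\), we have \(\cA = \lim (\cA_i - \gamma_n)\) with \(\gamma_n \in D(\cA_i)\). So \(\cA\) also lies over a limit point of \(h_i+\gamma_n\), which gives
\[
z + \gamma \in h_i + \overline{D(\cA_i)} + N.
\]
The claim follows, since \(D(\cA_i)\) is degenerate.

(2) Let \(O\) be a compact neighbourhood of \(z\). The set of \(\gamma \in V \cap O\) with \(\cP_L[\gamma,R] = p\) is relatively dense in \(E\). So finitely many of its \(V\)-translates cover \(V \cap O\), and its closure in \(H\) has interior. For the last claim, a constant value would have \(\kappa\) elements, by (1), yet contain \(\sC(z)\).
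\end{proof}

Let \(\B\) be the product of \(\hat\Gamma_L\) with the unit ball of \(E^\star\), on which we may assume that \(L\) and \(M\) have norm at most \(1/2\). The sets \(L^n\B\) decrease to \(N_L\). Define \(\B'\) similarly from \(\Gamma_M\).

\begin{lemma}\label{lem:zoom}
There is \(C \in \N\) such that the following hold for all \(n \geq 0\).
\begin{enumerate}
\item If \(w + L^n\B\) misses \(Z\), then \(\sC\) is constant on \(w+L^{n+C}\B\).
\item If \(w \in Z\), then \(w+L^n\B\) contains two translates of \(L^{n+C}\B\) on which \(\sC\) takes different constant values.
\end{enumerate}
The same holds for \(M\) and \(\B'\).
\end{lemma}

\begin{proof}
Write \(L^{-n}w = v+w'\), with \(w' \in \B\), \(v \in V\) and \(|v|\) uniformly bounded. By \eqref{eq:fibres}, \(\Sigma_{L^n(v+h)} = \sigma_L^n(\Sigma_h - v)\). By \eqref{eq:agree}, the \(R\)-patch at the origin of \(\sigma_L^n(\cP'-v)\) is determined by \(\cP'[0,R']\), for a fixed \(R'\). Only finitely many such \(R'\)-patches occur over \(\B+\B+\B\). So, up to renaming patches, there are only finitely many functions \(h \mapsto \sC(L^n(v+h))\) on that set. For each of them, (1) follows from local constancy off \(Z\), and (2) from Lemma \ref{lem:Z}(2). The constant is uniform in \(w'\), by compactness and \(N_L\)-invariance.
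\end{proof}

\begin{proposition}\label{prop:faces}
Suppose that \(z \in Z\) has a neighbourhood in which \(Z \subseteq z+J\), where \(J = J(V')\) and \(V' \neq V\). Then powers of \(L\) and \(M\) induce a pair of lattice or unit type on \(E/E'\), and \(\dim E/E' \geq 2\).
\end{proposition}

\begin{proof}
Write \(J = E'^\star \times J_f\) and \(\bar V = V/V'\).

\emph{Case 1: \(E'^\star \neq E^\star\).} Take a small neighbourhood \(O \times O_f\) of \(z\), with \(O\) an open ball. Removing from \(O\) the translate of \(E'^\star\) through its centre leaves one or two components. After shrinking \(O_f\), the function \(\sC\) is constant on the product of each component with \(O_f\). By Lemma \ref{lem:Z}(2) there are two components, with different values. So \(\dim E^\star/E'^\star = 1\). Also \(J_f = V_f\), since otherwise some connected slice \(O \times \{y\}\) would miss \(Z\). Thus the eigenvalues of \(L\) and \(M\) on \(\bar V\) are units.

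The map \(\bar V \to E^\star/E'^\star \cong \R\) is injective, as \(L\) would be both expanding and unimodular on its kernel. So \(L\) and \(M\) act on \(\bar V\) as real scalars, generating a number field \(K \subseteq \R\). As the stable subspace of \(\bar V_\R\) is a line, \(\bar V\) has dimension one over \(K\). This is unit type.

\emph{Case 2: \(E'^\star = E^\star\).} Now \(\bar V_\R = E/E'\). The images \(\cU_n\) of \(L^n\B\) and \(\cU_m'\) of \(M^m\B'\) in \(H/J\) are compact open subgroups, and each sequence is a neighbourhood base at zero. We may take the given neighbourhood of \(z\) to be \(N\)-invariant, so that it contains all sets used below when \(n\) is large.

Let \(m\) be the largest index with \(\cU_n \subseteq \cU_m'\). The index of \(\cU_{n+C}\) in \(\cU_n\) is constant, so there is \(C'\), independent of \(n\), with \(\cU_{n+C} \not\subseteq \cU'_{m+C'}\). By Lemma \ref{lem:zoom}(2), we can therefore choose \(w_1,w_2 \in z+L^n\B\) with \(\sC(w_1) \neq \sC(w_2)\), such that neither \(w_i - z\) maps into \(\cU'_{m+C'}\). Then \(w_i + M^{m+C'}\B'\) misses \(Z\).

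Let \(h \in M^{m+C'+C}\B'\). By Lemma \ref{lem:zoom}(1) for \(M\), we have \(\sC(w_i+h) = \sC(w_i)\). So \(\sC\) is not constant on \(z+h+L^n\B\). By the same lemma for \(L\), the set \(z+h+L^{n-C}\B\) meets \(Z\), and so \(h\) maps into \(\cU_{n-C}\). We have shown that
\[
\cU_n \subseteq \cU_m' \quad \text{and} \quad \cU'_{m+C'+C} \subseteq \cU_{n-C}.
\]
So \(\cU_n\) has bounded index in \(\cU_m'\).

Let \(\bar\Gamma_L\) and \(\bar\Gamma_M\) be the images of our lattices in \(\bar V\). The kernel of \(\bar V_f \to H/J\) contains the images of \(N_L\) and \(N_M\) as compact open subgroups, and these lie in the closures of \(L^n\bar\Gamma_L\) and \(M^m\bar\Gamma_M\), respectively, for all \(n\) and \(m\). It follows that, for a fixed integer \(q\),
\[
qL^n\bar\Gamma_L \subseteq M^m\bar\Gamma_M \subseteq q^{-1}L^n\bar\Gamma_L .
\]
So \(\det(L^{-n}M^m)\) takes finitely many values on \(\bar V\). After passing to powers, \(|\det L| = |\det M|\) there, and \(m = n+O(1)\).

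The matrices \(L^{-n}M^n\) on \(\bar V\) thus have determinant \(\pm1\) and bounded denominators. Their entries are linear recurrence sequences. After clearing denominators, they satisfy monic integer recurrences by Fatou's lemma, so are eventually periodic modulo any integer. Hence the lattice \(L^{-n}M^n\bar\Gamma_M\) is the same for all positive multiples \(n\) of some \(j\). The lattice \(M^j\bar\Gamma_M\) then shows that \((L^j,M^j)\) has lattice type.

Finally, if \(\dim E/E' = 1\), then either \(|L|=|M|\) on \(\bar V = \Q\), or \(K\) is real quadratic and has unit rank one. In both cases positive powers of \(L\) and \(M\) agree on \(\bar V\), contradicting (I).
\end{proof}

By Lemma \ref{lem:Z}(1), the points to which Proposition \ref{prop:faces} applies are dense in \(Z\). So \(Z\) is covered by those cosets in that lemma whose subspaces satisfy its conclusion. These subspaces are the \(V_j\). Together with Lemma \ref{lem:Z}(2), this proves parts (1) and (2) of Theorem \ref{thm:rigidity}. For part (3), we use the fact that subspaces of codimension two do not disconnect \(E\).

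\begin{proposition}\label{prop:kappa}
We have \(\kappa = 1\).
\end{proposition}

\begin{proof}
Let \(\cA\) be a pair from \(\Sigma_h\) and \(\gamma \in D(\cA)\). Two distinct patches of \(\sC(h+\gamma)\) agree on some ball of radius \(R_0\), on which at least \(\kappa\) different restrictions occur. So \(h+\gamma \in Z\). These points lie in a compact set and \(V \cap J(V_j) = V_j\), so \(D(\cA)\) is within bounded distance of \(\bigcup E_j\). Two points sufficiently distant from this union can be joined by a path that stays so: move radially outwards and follow the dilate of a path in the connected complement. So, outside a bounded neighbourhood of \(\bigcup E_j\), either \eqref{eq:match} always holds or it always fails.

For any pair \(\cA\), let \(\alpha_\cA(t)\) be the proportion of \(x \in t+B_\rho\) satisfying \eqref{eq:match}. As \(\Xi\) has finitely many LI-classes, for each \(\epsilon>0\) we can choose \(\rho\) so that \(\alpha_\cA(t) \notin (\epsilon,1-\epsilon)\) for all \(\cA \in \Xi\) and \(t \in E\).

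Let \(r \in \Ret_L\) and \(\cA_n = (\cP_L,\cP_L - L^nr)\). The sequence \(L^nr\) is bounded in \(H\) and accumulates only on \(N\). So every limit of translates of the \(\cA_n\), as \(n \to \infty\), lies in \(\Xi\). For large \(n\), it follows that \(\alpha_{\cA_n}\) also avoids \((\epsilon,1-\epsilon)\). This function is continuous and equals \(1\) at the origin. So, if \(\epsilon<1/2\), it is at least \(1-\epsilon\) everywhere.

Now suppose that some \(\Sigma_h\) contains a separated pair \(\cA\). On \(B_{c+1}\) it agrees with a pair \((\cP_L-\gamma,\cP_L-\gamma')\), where \(\gamma\) and \(\gamma'\) are so close to \(h\) that \(\gamma-\gamma' \in \Gamma_L\). Write \(\gamma-\gamma'\) as a signed sum of \(k\) elements of \(\Ret_L\), and take \(\epsilon < 1/(k+2)\). For large \(n\), by the previous paragraph, \(\cP_L - L^n\gamma\) and \(\cP_L - L^n\gamma'\) satisfy \eqref{eq:match} at a proportion at least \(1-k\epsilon>0\) of the points of \(B_\rho\). But on \(L^nB_1\) this pair agrees with \(\sigma_L^n\cA\), which is LI to \(\cA\) and so is separated. This is a contradiction.
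\end{proof}

So \(\sC\) is single-valued off the nowhere dense set \(Z\). The second inclusion in Theorem \ref{thm:rigidity}(3) holds by definition. If the first failed, some \(\sC(z)\) with \(z \in \mathrm{int}\,W_a\) would contain a patch without colour \(a\) at the origin. By Lemma \ref{lem:Z}(2), the same would hold at a point of \(W_a \setminus Z\), which is impossible. This completes the proof of Theorem \ref{thm:rigidity}. \qed

\section{Examples}\label{sec:examples}

The first two examples prove the converse in Theorem \ref{thm:B}.

\begin{example}[Lattice type]\label{ex:lattice}
This is the construction used for number fields in \cite{CS26}. Suppose that \(L^n\Gamma = M^n\Gamma \subseteq \Gamma\) for all \(n\). Colour each non-zero \(\gamma \in \Gamma\) by the parity of the largest \(n\) with \(\gamma \in L^n\Gamma\), and colour the origin as even. For the resulting pattern \(\cP\), both \(L^2\cP\) and \(M^2\cP\) equal the restriction of \(\cP\) to \(L^2\Gamma\), from which \(\cP\) is locally derivable.

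Fix \(\gamma_0 \in \Gamma \setminus L\Gamma\). Each patch at the origin recurs along \(L^{2n}\gamma_0 + L^{2n+1}\Gamma\) for large \(n\), so \(\cP\) is repetitive. If \(g \neq 0\) were a period, then \(L^n\gamma_0\) would have the colour of \(g\) for all large \(n\), which is false.

For instance, take \(\Gamma = \Z^2\), \(L = 2^kA\) and \(M = 2^kA'\), with any \(A,A' \in \mathrm{GL}_2(\Z)\) and \(k\) large. So exceptional pairs need not commute.
\end{example}

\begin{example}[Unit type]\label{ex:unit}
Let \(K\) have a real place \(v\), and write \(\gamma^\star\) for the image of \(\gamma\) in \(K_v\). The cut and project set
\[
\cP = \{\gamma \in \mathcal O_K \mid 0 \leq \gamma^\star < 1\} \subseteq (K \otimes \R)/K_v
\]
is non-periodic and, having a half-open window, repetitive. If a unit \(\lambda\) acts as an expansion, then \(\lambda^2\cP\) has window \([0,(\lambda^\star)^2)\). The interval \([0,1)\) is a finite union of \(\mathcal O_K\)-translates of this one. So \(\cP = \lambda^2\cP+F\) for a finite set \(F\), and \(\cP\) is \(\lambda^2\)-sub for every such unit at once. See \cite{HKW25} for a general characterisation of substitutional Euclidean cut and project sets.

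For a planar instance, let \(\theta = 2\cos(2\pi/7)\), let \(K = \Q(\theta)\) and take \(v\) with \(\theta^\star = 2\cos(4\pi/7)\). The independent units \(\theta\) and \(\theta(1+\theta)\) act as
\[
L \approx \mathrm{diag}(1.247,-1.802), \qquad M \approx \mathrm{diag}(2.802,1.445).
\]
\end{example}

\begin{example}[Similarities]
Let \(L\) and \(M\) be similarities with multiplicatively independent scaling factors. The pair is not exceptional. In lattice type the two determinants have equal modulus. In unit type the two units would have proportional logarithmic embeddings, and so a common power. Theorem \ref{thm:B} therefore gives a full rank lattice of periods, in agreement with \cite{HRS05,CD08}.
\end{example}

\begin{example}[The role of independence]
It is not enough to assume that \(L^a \neq M^b\) for all \(a,b \geq 1\). The product of two copies of a weakly mixing self-similar tiling of \(\R\), with factor \(\lambda\), is substitutional for both \(\mathrm{diag}(\lambda,\lambda)\) and \(\mathrm{diag}(\lambda,\lambda^2)\). These have no common power, but the product is weakly mixing.
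\end{example}

\begin{thebibliography}{HKW25}

\bibitem[Ber83]{Ber83} D.~Berend, Multi-invariant sets on tori, \emph{Trans. Amer. Math. Soc.} 280 (1983), 509--532.

\bibitem[BFY25]{BFY25} \'A.~Bustos-Gajardo, R.~Fokkink and R.~Yassawi, Cobham's theorem for the Gaussian integers, arXiv:2510.01440.

\bibitem[BG13]{BG13} M.~Baake and U.~Grimm, \emph{Aperiodic Order, Vol.~1}, Cambridge University Press, 2013.

\bibitem[BK13]{BK13} M.~Barge and J.~Kellendonk, Proximality and pure point spectrum for tiling dynamical systems, \emph{Michigan Math. J.} 62 (2013), 793--822.

\bibitem[Bur26]{Bur26} L.~Burnett, Generalizing Cobham's theorem to \(F\)-automata, arXiv:2611.36743.

\bibitem[Cas59]{Cas59} J.~W.~S.~Cassels, On a problem of Steinhaus about normal numbers, \emph{Colloq. Math.} 7 (1959), 95--101.

\bibitem[CD08]{CD08} M.~I.~Cortez and F.~Durand, Self-similar tiling systems, topological factors and stretching factors, \emph{Discrete Comput. Geom.} 40 (2008), 622--640.

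\bibitem[Cob69]{Cob69} A.~Cobham, On the base-dependence of sets of numbers recognizable by finite automata, \emph{Math. Systems Theory} 3 (1969), 186--192.

\bibitem[CS26]{CS26} F.~L.~Chiera and T.~Safer, A Cobham theorem for expansive bases in orders of number fields, arXiv:2611.27882.

\bibitem[Dur11]{Dur11} F.~Durand, Cobham's theorem for substitutions, \emph{J. Eur. Math. Soc.} 13 (2011), 1799--1814.

\bibitem[Eve84]{Eve84} J.-H.~Evertse, On sums of \(S\)-units and linear recurrences, \emph{Compositio Math.} 53 (1984), 225--244.

\bibitem[Fur67]{Fur67} H.~Furstenberg, Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation, \emph{Math. Systems Theory} 1 (1967), 1--49.

\bibitem[Fur81]{Fur81} H.~Furstenberg, \emph{Recurrence in Ergodic Theory and Combinatorial Number Theory}, Princeton University Press, 1981.

\bibitem[HKW25]{HKW25} E.~Harriss, H.~Koivusalo and J.~J.~Walton, When is a cut and project set substitutional?, arXiv:2512.13659.

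\bibitem[Hos00]{Hos00} B.~Host, Some results of uniform distribution in the multidimensional torus, \emph{Ergodic Theory Dynam. Systems} 20 (2000), 439--452.

\bibitem[HRS05]{HRS05} C.~Holton, C.~Radin and L.~Sadun, Conjugacies for tiling dynamical systems, \emph{Comm. Math. Phys.} 254 (2005), 343--359.

\bibitem[KS10]{KS10} R.~Kenyon and B.~Solomyak, On the characterization of expansion maps for self-affine tilings, \emph{Discrete Comput. Geom.} 43 (2010), 577--593.

\bibitem[Kwa16]{Kwa16} J.~Kwapisz, Inflations of self-affine tilings are integral algebraic Perron, \emph{Invent. Math.} 205 (2016), 173--220.

\bibitem[Mos92]{Mos92} B.~Moss\'e, Puissances de mots et reconnaissabilit\'e des points fixes d'une substitution, \emph{Theoret. Comput. Sci.} 99 (1992), 327--334.

\bibitem[Pra99]{Pra99} B.~Praggastis, Numeration systems and Markov partitions from self-similar tilings, \emph{Trans. Amer. Math. Soc.} 351 (1999), 3315--3349.

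\bibitem[Sch60]{Sch60} W.~M.~Schmidt, On normal numbers, \emph{Pacific J. Math.} 10 (1960), 661--672.

\bibitem[Sem77]{Sem77} A.~L.~Semenov, Presburgerness of predicates regular in two number systems, \emph{Siberian Math. J.} 18 (1977), 289--300.

\bibitem[Sol97]{Sol97} B.~Solomyak, Dynamics of self-similar tilings, \emph{Ergodic Theory Dynam. Systems} 17 (1997), 695--738.

\bibitem[Sol98]{Sol98} B.~Solomyak, Nonperiodicity implies unique composition for self-similar translationally finite tilings, \emph{Discrete Comput. Geom.} 20 (1998), 265--279.

\bibitem[Sol07]{Sol07} B.~Solomyak, Pseudo-self-affine tilings in \(\R^d\), \emph{J. Math. Sci.} 140 (2007), 452--460.

\bibitem[SS73]{SS73} H.~G.~Senge and E.~G.~Straus, PV-numbers and sets of multiplicity, \emph{Period. Math. Hungar.} 3 (1973), 93--100.

\bibitem[Wal25]{Wal25} J.~J.~Walton, Recognisability for generalised hierarchical pattern spaces of finite local complexity, arXiv:2509.21001.

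\end{thebibliography}

\end{document}
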